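# The inverse conductivity problem on a surface: measurable coefficients and one boundary arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact connected surface with boundary, orientable or not, carrying a bounded measurable uniformly elliptic conductivity tensor, symmetric or not. We prove that the Dirichlet-to-Neumann operator on any nonempty open subset $\Gamma$ of the boundary determines the surface and the tensor, up to a quasiconformal homeomorphism fixing $\Gamma$. The same holds for the Neumann-to-Dirichlet operator. The proof describes the surface and its conductivity in terms of the data alone. Michel's reconstruction theorem requires an oriented surface, a symmetric $C^3$ tensor and data on the whole boundary.

*Keywords:* Calderón problem, partial data, Riemann surface, quasiregular map, Runge approximation.

Section 1 formulates the problem, and Section 2 transfers it to a closed Riemann surface. Section 3 reviews earlier work, states the main result (Theorem 2) and proves two tools. The first is that exponential growth rates of solutions are subharmonic. The second is a Runge theorem for solutions without zeros. Section 4 recovers in turn the complex structure, the periods of the solutions and their interior values.

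## 1. Conductivity structures

Let $M$ be a smooth compact connected surface with nonempty boundary and an auxiliary Riemannian metric. A *conductivity* is a bounded measurable field $\sigma$ of real endomorphisms of $TM$ such that $\langle\sigma\xi,\xi\rangle\ge c|\xi|^2$ for some $c>0$. Put
$$Q_\sigma(u,v)=\int_M\langle\sigma\nabla u,\nabla v\rangle .$$
A *solution* is a function $u\in H^1$ with $Q_\sigma(u,v)=0$ for all $v\in H^1_0$. Its *current* is the functional $v|_{\partial M}\mapsto Q_\sigma(u,v)$.

A quasiconformal homeomorphism $F$, which we allow to reverse local orientations, preserves $H^1$. It transports $Q_\sigma$ to $Q_{F_*\sigma}$, where in coordinates
$$F_*\sigma=\big(DF\,\sigma\,DF^t/|\det DF|\big)\circ F^{-1}.$$

### 1.1. Factorization of a conductivity

On an oriented surface, the measurable Riemann mapping theorem gives a complex structure, with quasiconformal charts, in which the symmetric part of $\sigma$ is scalar. In these charts
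$$Q_\sigma(u,v)=\int dv\wedge(a*du+b\,du),$$
where $a>0$, $b$ is real, and $a,1/a,b$ are bounded. A real function $u$ is a solution exactly when the form
$$\alpha=du+i(a*du+b\,du)\tag{1}$$
is closed. Since $\alpha^{1,0}=(1+a+ib)\partial u$ and $\alpha^{0,1}=(1-a+ib)\bar\partial u$, we have
$$\alpha^{0,1}=\mu\,\overline{\alpha^{1,0}},\qquad \mu=\frac{1-a+ib}{1+a-ib},\qquad |\mu|\le\kappa<1.\tag{2}$$
The complex structure and the function $\mu$ together determine $\sigma$.

Below, $\nu$ denotes a measurable complex function with $|\nu|\le\kappa$, and
$$D_\nu f=\bar\partial f-\nu\overline{\partial f}.$$
This operator is only real-linear. A function $f\in H^1_{loc}$ is *$\nu$-holomorphic* if $D_\nu f=0$. A *$\nu$-differential* is a form which is locally the differential of such a function. These functions are quasiregular, and we use the following standard facts [AIM].

**(Q1)** A nonconstant quasiregular function is locally a holomorphic function composed with a quasiconformal map. Hence its fibres are discrete, $\partial f\ne0$ almost everywhere, and the identity theorem, the argument principle and Hurwitz's theorem hold.

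**(Q2)** For discs $V\Subset V'$, a $\nu$-holomorphic function satisfies, uniformly in $\nu$,
$$\|df\|_{L^2(V)}\le C\sup_{V'}|f|,\qquad \operatorname{osc}_Vf\le C\|df\|_{L^2(V')}.$$
Locally bounded sequences are normal, even if $\nu$ varies, and their limits are quasiregular or constant. If $\nu$ is fixed, the limits are $\nu$-holomorphic.

**(Q3)** There is $p=p(\kappa)>2$ such that, uniformly in $\nu$,
$$\|w\|_{W^{1,p}(V)}\le C\big(\|D_\nu w\|_{L^p(V')}+\|w\|_{H^1(V')}\big).$$

**(Q4)** If $\nu$ is supported in the closed unit disc $\overline{\mathbb D}$, then $D_\nu\varphi=0$ has a unique *principal* solution $\varphi=z+O(1/z)$. It is a quasiconformal homeomorphism of $\mathbb C$, its derivatives are bounded in $L^p_{loc}$ uniformly in $\nu$, and $\varphi(\mathbb D)\subset2\mathbb D$. The map $\nu\mapsto\varphi-z$ is continuous from $L^\infty$ to $C_0(\mathbb C)$ and has relatively compact range. A uniform limit of such maps is quasiconformal, and the inverses also converge uniformly.

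### 1.2. The local boundary operators

Let $\Gamma\subset\partial M$ be open and nonempty.

For $h\in C_c^\infty(\Gamma)$, let $\Lambda^\Gamma_\sigma h$ be the restriction to $\Gamma$ of the current of the solution with trace $h$.

For a smooth density $h$ of integral zero, compactly supported in $\Gamma$, let $\Sigma^\Gamma_\sigma h$ be the trace on $\Gamma$, modulo constants, of the solution with current $h$.

By density, these operators extend to data in $H^{1/2}$ and $H^{-1/2}$, respectively, with compact support in $\Gamma$. By *the data* we mean $\Gamma$ together with **one** of the two operators. We speak accordingly of the Dirichlet case and the Neumann case.

## 2. The doubled surface

Fix an open arc $I$ whose closure is a compact arc in $\Gamma$. Glue one side of the square
$$E=\{|\operatorname{Re}z|<7,\ |\operatorname{Im}z|<7\}$$
to $\bar I$, and give $E$ the conductivity $1$. The result $X=M\cup\bar E$ is bi-Lipschitz equivalent to a smooth compact surface with boundary.

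A *potential* is a real solution on $X\setminus\{|z|\le2\}$ which is $H^1$ outside every larger disc and has zero trace on $\partial X$. In the Neumann case we require zero current instead. Let $\mathcal H$ be the space of restrictions of potentials to $\{2<|z|<6\}$.

**Lemma 1.** *The data determine $\mathcal H$. For every polynomial $T$, the space $\mathcal H$ contains a function $\operatorname{Re}T(1/z)+u_0$ with $u_0$ harmonic on $\{|z|<6\}$.*

*Proof.* A function $u$ is a potential exactly when the following conditions hold.

- $u|_M$ is a solution whose trace, or current in the Neumann case, is supported in $\bar I$.
- $u|_E$ is $H^1$ away from the disc and has the same trace on $I$ as $u|_M$. In the Dirichlet case it vanishes on the other three sides.
- The current $j$ of $u|_M$ satisfies $\int_E\nabla u\cdot\nabla v+\langle j,v\rangle=0$ for every Lipschitz $v$ that vanishes near the disc and, in the Dirichlet case, on $\partial X$.

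In the last condition, either $v|_{\partial M}$ or $j$ is supported in $\bar I$. So $M$ enters only through the graph of the given operator.

For the second assertion, cut off $\operatorname{Re}T(1/z)$ inside $\{|z|<1\}$ and correct the error by the Lax–Milgram theorem. The Neumann compatibility condition holds because $\operatorname{Re}T(1/z)$ has zero flux around $0$. ∎

If $X$ is orientable, let $\tilde X=X$, oriented by $z$. Otherwise let $\tilde X$ be the orientation cover, with involution $\iota$. Let $S$ be the double of $\tilde X$, with reflection $\tau$. Then $S$ is closed, connected and oriented, and $X=S/G$, where $G=\{1,\tau\}$ or $G=\{1,\tau,\iota,\tau\iota\}$.

Pull the conductivity back to $S$ and apply §1.1. Then $S$ is a compact Riemann surface on which $G$ acts by holomorphic and antiholomorphic maps. Smoothness on $S$ refers to this structure, and norms refer to a $G$-invariant conformal metric.

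Identify $E$ with its lift to $\tilde X$ on which $z$ is holomorphic. Let $P$ and $B_r$ be the preimages in $S$ of $\{z=0\}$ and $\{|z|<r\}$. Put
$$\Omega=S\setminus\bar B_2,\qquad \Omega_0=B_6\setminus\bar B_2,\qquad A=B_5\setminus\bar B_3 .$$
The coefficient $\mu$ vanishes on $B_6$.

For a function or form $f$, let $g^\sharp f=g^*f$ if $g\in G$ is holomorphic, and $g^\sharp f=\overline{g^*f}$ otherwise. Reversing the orientation preserves $a$ and changes the sign of $b$. Thus $g^\sharp\mu=\mu$, and $g^\sharp$ commutes with $D_\mu$.

Define a character $s$ of $G$ by $s(\iota)=1$, with $s(\tau)=-1$ in the Dirichlet case and $s(\tau)=1$ in the Neumann case. Call $f$ *invariant* if $g^\sharp f=f$ for all $g$, and *symmetric* if $g^\sharp f=s(g)f$ for all $g$. Averaging over $G$ projects onto either class without increasing invariant norms. By odd or even reflection, potentials correspond exactly to real symmetric solutions on $\Omega$. Their forms (1) are symmetric.

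We use two real vector spaces.

- $\mathcal E$ consists of the symmetric holomorphic functions $h$ on $\Omega_0$ whose real part, on $E\cap\Omega_0$, belongs to $\mathcal H$. It is known from the data. By (1), $dh$ extends uniquely to a symmetric $\mu$-differential $\alpha_h$ on $\Omega$.
- $\mathcal F$ consists of the symmetric $\mu$-holomorphic functions on $\Omega$. Restriction identifies it with a subspace of $\mathcal E$. We write $\mathcal F^\times$ for the set of its elements that have no zero in $\Omega$.

A *system* is a $G$-invariant union of finitely many disjoint closed discs in $\Omega$, each with piecewise smooth boundary and each meeting $B_3$. A system has arbitrarily small neighbourhoods that are systems. So does an invariant finite disjoint union of smooth compact arcs in $\Omega$, each meeting $B_3$.

## 3. Uniqueness theorems

### 3.1. Anisotropic conductivity

When the conductivity is just a conformal structure, the surface was recovered by Lassas and Uhlmann [LU], Belishev [Be], and Henkin and Michel [HM]. Michel [Mi], building on Henkin–Santacesaria [HS] and Henkin–Novikov [HN], reconstructs an oriented surface with a $C^3$ conductivity from full data. Cârstea, Liimatainen and Tzou [CLT] determine a smooth surface and a potential, also from full data.

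For data on an arbitrary open subset of the boundary, uniqueness is due to Imanuvilov, Uhlmann and Yamamoto in planar domains [IUY1–3], and to Guillarmou and Tzou on a given Riemann surface [GT]. These results require several derivatives of the conductivity.

Bounded measurable conductivities on a simply connected planar domain, with full data, were treated by Astala and Päivärinta [AP]. Astala, Lassas and Päivärinta [ALP] extended this to symmetric tensors. Their Theorem 2.3 allows partial data on such a domain, but needs both $\Lambda^\Gamma_\sigma$ and $\Sigma^\Gamma_\sigma$.

The following theorem removes these restrictions simultaneously.

**Theorem 2.** *Let $M_1,M_2$ be compact connected surfaces with boundary, and let $\sigma_1,\sigma_2$ be conductivities on them as in Section 1. Identify a nonempty open subset of $\partial M_1$ with an open subset of $\partial M_2$ by a diffeomorphism, and call it $\Gamma$. The following are equivalent:*

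1. $\Lambda^\Gamma_{\sigma_1}=\Lambda^\Gamma_{\sigma_2}$.
2. $\Sigma^\Gamma_{\sigma_1}=\Sigma^\Gamma_{\sigma_2}$.
3. *There is a quasiconformal homeomorphism $F:M_1\to M_2$ with $F|_\Gamma=\mathrm{id}$ and $F_*\sigma_1=\sigma_2$.*

*The procedure of §4.5 produces a representative of $(M,\sigma)$ from either operator.*

The proof is completed in §4.5.

**Remarks.** For dimension at least three, the preprint [O1] announces uniqueness from one boundary patch for smooth metrics. The preprint [O2] announces that uniqueness fails in dimension three for bounded measurable scalar conductivities. Neither is used here.

One cannot in general apply voltages and measure currents on disjoint sets. Take arcs $\Gamma_1,\Gamma_2$ of the unit circle with disjoint closures, and a nonconstant harmonic function $\theta$, smooth and positive on $\overline{\mathbb D}$, equal to $1$ on both arcs. The substitution $u\mapsto u/\theta$ shows that the conductivities $1$ and $\theta^2$ give the same currents on $\Gamma_2$ for voltages supported in $\Gamma_1$. This is the mechanism of [DKN].

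### 3.2. Isotropic conductivity

To our knowledge, the next statement is new even for a disc.

**Corollary 3.** *On a given compact connected Riemannian surface with boundary, a measurable scalar conductivity bounded above and below by positive constants is determined almost everywhere by either local operator on any boundary arc.*

*Proof.* If both conductivities are scalar, the map $F$ of Theorem 2 is conformal. It fixes a boundary arc pointwise, so it is the identity by reflection and analytic continuation. ∎

### 3.3. Growth of sequences of solutions

The next lemma is the subexponential growth theorem of Astala and Päivärinta [AP, §7]. We give a version of their argument, since our coefficient is complex.

**Lemma 4.** *Fix $\nu$ supported in $\overline{\mathbb D}$. For $k>0$, let $\delta_k$ be the supremum of $\|\varphi-z\|_\infty$ over all constants $|\lambda|=1$ and all principal solutions of*
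$$\bar\partial\varphi=\lambda\nu\,e^{-2ik\operatorname{Im}\varphi}\,\overline{\partial\varphi}.$$
*Then $\delta_k\to0$ as $k\to\infty$.*

*Proof.* Take solutions $\varphi_k$, with constants $\lambda_k$, along a sequence $k\to\infty$. By (Q4) we may assume that $\lambda_k\to\lambda$, $\varphi_k\to\varphi$, and $\psi_k=\varphi_k^{-1}\to\psi=\varphi^{-1}$ uniformly. It suffices to show that $\psi$ is the identity.

Put $e_t(z)=e^{-2it\operatorname{Im}z}$ and $m_k=-\lambda_k\,\nu\circ\psi_k$. The functions $m_k$ are supported in $2\overline{\mathbb D}$, and the formula for the derivative of an inverse gives
$$\partial_{\bar z}\psi_k=e_km_k\,\partial_z\psi_k .$$
For continuous compactly supported $\nu'$, we have $\nu'\circ\psi_k\to\nu'\circ\psi$ uniformly, and
$$\int|(\nu-\nu')\circ\psi_k|=\int|\nu-\nu'|\,J_{\varphi_k}.$$
The Jacobians of $\varphi_k$ and $\varphi$ are bounded in $L^{p/2}_{loc}$. Approximating $\nu$ in the dual Lebesgue space shows that $m_k\to-\lambda\,\nu\circ\psi$ in $L^1$. Since $|m_k|\le\kappa$, these functions converge in $L^2$, and they converge strongly as multiplication operators on $L^2$.

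Let $\mathcal S$ be the Beurling transform and put $\mathcal S_t=e_{-t}\mathcal Se_t$. From $\partial_z\psi_k=1+\mathcal S\partial_{\bar z}\psi_k$ we obtain
$$\partial_{\bar z}\psi_k=\sum_{n\ge0}e_{(n+1)k}\;m_k\mathcal S_{nk}\,m_k\cdots\mathcal S_k\,m_k .$$
The $n$th term has $L^2$ norm at most $C\kappa^n$. The symbol of $\mathcal S_t$ is a translate of $\bar\xi/\xi$ and tends pointwise to a constant as $t\to\infty$. So $\mathcal S_t$ converges strongly.

Each term is therefore $e_{(n+1)k}$ times a sequence that converges in $L^2$, and it tends weakly to zero by the Riemann–Lebesgue lemma. Hence $\psi$ is entire. Since $\psi-z$ vanishes at infinity, $\psi=z$. ∎

**Lemma 5.** *Fix $\nu$ and a disc $V\subset\mathbb C$. If $f$ is $\nu$-holomorphic near $\bar V$, then*
$$\sup_V|f|e^{-k\operatorname{Re}z}\le e^{o(k)}\max_{\partial V}|f|e^{-k\operatorname{Re}z}\qquad(k\to+\infty),$$
*where $o(k)$ is independent of $f$.*

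*Proof.* Rescale so that $V=\mathbb D$, and replace $\nu$ by zero outside $\mathbb D$. Let $x\in\mathbb D$ with $c=f(x)\ne0$. Send $\varphi\in z+C_0(\mathbb C)$ to the principal solution with coefficient
$$\nu\,(\bar c/c)\,e^{-2ik\operatorname{Im}(\varphi-\varphi(x))}.$$
By (Q4) and Schauder's theorem, this map has a fixed point $\varphi$. Lemma 4 gives $|\varphi-z|\le\delta_k$.

The function $f_1=c\,e^{k(\varphi-\varphi(x))}$ is $\nu$-holomorphic and has no zero, while $f_1-f$ vanishes at $x$. By the argument principle, $|f|<|f_1|$ cannot hold on the whole circle. At some $z\in\partial\mathbb D$ we therefore have
$$|f(z)|\ge|f(x)|\,e^{k\operatorname{Re}(z-x)-2k\delta_k}.\qquad∎$$

Let $(\alpha_k)$ be a sequence of $L^2_{loc}$ forms, indexed by an infinite set of positive integers. Its *growth function* is
$$\Theta(x)=\inf_{V\ni x}\ \limsup_{k\to\infty}\frac1k\log\|\alpha_k\|_{L^2(V)},$$
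where $V$ runs over the neighbourhoods of $x$. It is upper semicontinuous. We count the constant $-\infty$ as subharmonic.

**Proposition 6.** *If the $\alpha_k$ are $\nu$-differentials for a fixed $\nu$, and $\Theta<+\infty$ everywhere, then $\Theta$ is subharmonic.*

*Proof.* Suppose not. Then there are a closed coordinate disc and a harmonic polynomial $h$ such that the maximum of $\Theta-h$ on the disc exceeds its maximum on the boundary. The same holds with $h$ replaced by $\phi=h-\varepsilon|z|^2$, for small $\varepsilon>0$, or by any small translate $\phi(\cdot-t)$.

We first arrange that $\nabla\phi\ne0$ at a maximum point, by a translation device from viscosity theory [BB]. The function $m(t)=\max(\Theta-\phi(\cdot-t))$ is Lipschitz. Where it is differentiable, $\nabla m(t)=\nabla\phi(x_t-t)$ for any maximum point $x_t$. If this gradient vanished almost everywhere near $0$, then $m$ would be constant there, and $\phi(x_0-t)\ge\phi(x_0)$ for small $t$. This contradicts $\Delta\phi<0$.

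After a translation, $\Theta-\phi$ thus has a finite local maximum at a point $x$ where $\nabla\phi\ne0$. Write
$$\phi=\phi(x)+\operatorname{Re}\zeta-\varepsilon|z-x|^2,$$
where $\zeta$ is a holomorphic coordinate centred at $x$. For suitable small $r,\delta>0$,
$$\Theta<\ell:=\Theta(x)+\operatorname{Re}\zeta-\delta\qquad\text{on }|\zeta|=r .$$

Let $f_k$ be the primitive of $\alpha_k$ that vanishes at $\zeta=-r$. By (Q2), the circle is covered by finitely many small discs $V_i$ such that $\operatorname{osc}_{V_i}f_k\le\exp(k\inf_{V_i}\ell)$ for large $k$. The function $\ell$ increases along both semicircles from $-r$ to $r$. Adding the oscillations along them gives $|f_k|\le Ce^{k\ell}$ on the circle.

By Lemma 5, $|f_k|\le e^{k\ell+o(k)}$ inside the circle. Then (Q2) gives $\Theta(x)\le\ell(x)=\Theta(x)-\delta$, a contradiction. ∎

This yields a Carleman estimate with an arbitrarily small exponential loss.

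**Corollary 7.** *Let $\nu$ vanish on $B_6$, let $\rho$ be real and harmonic on $S\setminus P$, and let $\delta>0$. There is $C$ such that, for all integers $k\ge0$,*
$$\|e^{-k\rho}\alpha\|_{L^2(S)}\le Ce^{\delta k}\|e^{-k\rho}d\alpha\|_{L^2(A)}$$
*whenever $\alpha,d\alpha\in L^2(S)$, $\alpha^{0,1}=\nu\overline{\alpha^{1,0}}$, $\alpha=0$ on $B_3$, and $d\alpha=0$ outside $A$.*

*Proof.* Since $\rho$ is bounded outside $B_3$, it suffices to treat large $k$. If the estimate fails, there are such forms $\alpha_k$, along a sequence $k\to\infty$, with
$$\|e^{-k\rho}\alpha_k\|_2=1,\qquad\|e^{-k\rho}d\alpha_k\|_2\le e^{-\delta k}.$$
Their growth function satisfies $\Theta\le\rho$ on $S\setminus P$. The set $\{\Theta=\rho\}$ is closed in $S\setminus P$. It is nonempty, since otherwise a finite cover of $S\setminus B_3$ would give $\|e^{-k\rho}\alpha_k\|_2\to0$.

We show that it is open. Let $x$ belong to it, put $m=\rho(x)-\delta/2$, and take a small disc $V\ni x$ on which $|\rho-\rho(x)|<\delta/2$. On $V$ we can write $\alpha_k=\alpha_k'+\beta_k$, where $\alpha'_k$ is a $\nu$-differential and $\|\beta_k\|_{L^2(V)}\le Ce^{km}$. Indeed, if $x\notin\bar A$, take $\beta_k=0$. If $x\in\bar A$, then $\nu=0$ on $V$, and the Cauchy transform gives a $(1,0)$-form with $d\beta_k=d\alpha_k$ and the stated bound.

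The growth function $\Theta'$ of $(\alpha_k')$ satisfies $\max(\Theta,m)=\max(\Theta',m)$. By Proposition 6, $\max(\Theta,m)-\rho$ is subharmonic on $V$. It is nonpositive and vanishes at $x$, so it vanishes identically. Since $\rho>m$ on $V$, we get $\Theta=\rho$ there.

Thus $\Theta=\rho$ on all of $S\setminus P$. This is impossible, because $\Theta=-\infty$ on $B_3$. ∎

### 3.4. Approximation by solutions without zeros

The constants in Lemma 8 and Proposition 9 depend on $\kappa$ but not otherwise on $\nu$.

**Lemma 8.** *Let $O\subset S$ be connected and open, let $V\subset O$ be nonempty and open, and let $L\subset O$ be compact. For every $\varepsilon>0$ there is $C_\varepsilon$ such that every $\nu$-differential $\alpha\in L^2(O)$ satisfies*
$$\|\alpha\|_{L^2(L)}\le C_\varepsilon\|\alpha\|_{L^2(V)}+\varepsilon\|\alpha\|_{L^2(O)} .$$

*Proof.* Otherwise there are $\nu_n$-differentials $\alpha_n$ whose norms equal $1$ on $O$, are at least $\varepsilon$ on $L$, and tend to $0$ on $V$. Pass to a weak limit $\alpha$. By (Q2), normalized local primitives converge locally uniformly to primitives of $\alpha$, which are quasiregular or constant. Since $\alpha=0$ on $V$, (Q1) gives $\alpha=0$ on $O$. Then (Q2) gives $\|\alpha_n\|_{L^2(L)}\to0$, a contradiction. ∎

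We pair $(1,0)$-forms with $(0,1)$-forms by $\langle\beta,R\rangle=\operatorname{Re}\int_S\beta\wedge R$. Put $\hat\beta=\beta-\overline{\nu\beta}$. Then
$$\langle\beta,D_\nu w\rangle=\operatorname{Re}\int_S\hat\beta\wedge dw.\tag{3}$$
Wherever $\hat\beta$ is closed, it is a $(-\bar\nu)$-differential.

**Proposition 9.** *Let $R$ be a $(0,1)$-form in $L^p(S)$.*

*(i) The equation $D_\nu w=R$ has a solution on $\Omega$ with*
$$\sup_\Omega|w|+\|w\|_{W^{1,p}(\Omega)}\le C_0\|R\|_p.$$
*Moreover, $w\mapsto(D_\nu w)|_{S\setminus B_1}$ maps $H^1(S)$ onto $L^2(S\setminus B_1)$.*

*(ii) Let $K$ be a system, $U$ an open neighbourhood of $K$, and $\varepsilon>0$. If $R=0$ on $U$, there is a solution with*
$$\sup_K|w|\le\varepsilon\|R\|_p,\qquad\|w\|_{W^{1,p}(\Omega)}\le C(K,U,\varepsilon)\|R\|_p .$$

*Proof.* For (i), put $K'=\emptyset$ and $H=H^1(S)$. For (ii), take a system $K'\subset U$ with $K\subset\operatorname{int}K'$, and put $H=H^1_0(S\setminus K')$. In both cases $S\setminus K'$ is connected.

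Stokes' formula gives $\|\partial w\|_2=\|\bar\partial w\|_2$. Hence $\|dw\|_2\le C\|D_\nu w\|_2$, and $D_\nu H$ is closed in $L^2$. If $\beta$ annihilates $D_\nu H$, then $\hat\beta$ is closed on $S\setminus K'$ by (3). Lemma 8 gives
$$|\langle\beta,R\rangle|\le\|R\|_2\big(C_\varepsilon\|\beta\|_{L^2(B_1)}+\varepsilon\|\beta\|_{L^2(S)}\big).$$
By the Hahn–Banach theorem,
$$R=D_\nu w_0+R_1+R_2,$$
where $w_0\in H$, $R_1$ vanishes outside $B_1$, $\|R_1\|_2\le C_\varepsilon\|R\|_2$, and $\|R_2\|_2\le\varepsilon\|R\|_2$.

In case (i), Lemma 8 applies with $L=O=S$, so its last term can be absorbed and we may take $R_2=0$. After subtracting the mean, $\|w_0\|_{H^1}\le C\|R\|_2$. This proves surjectivity, and (Q3) gives the estimate.

In case (ii), use (i) to solve $D_\nu w_1=R_2$ outside $B_1$ with $\|w_1\|_{H^1}\le C\varepsilon\|R\|_2$. Put $w=w_0+w_1$. In the interior of $K'$, the function $w$ equals $w_1$ and is $\nu$-holomorphic. By (Q3), $\sup_K|w|\le C\varepsilon\|R\|_2$ with $C$ independent of $\varepsilon$. The bound on $\Omega$ also follows from (Q3). ∎

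**Corollary 10.** *A symmetric $\mu$-holomorphic function $f_0$ near a system $K$ is a uniform limit on $K$ of elements of $\mathcal F$. In particular, $\mathcal F$ contains nonconstant functions.*

*Proof.* Take an invariant cutoff $\chi$ equal to $1$ near $K$. Apply (ii) to the bounded form $D_\mu(\chi f_0)$, and symmetrize $\chi f_0-w$. For the last assertion, take $f_0=z$ on a small disc in $E\cap B_3\cap\Omega$ and extend it by symmetry. ∎

We next require the approximants to have no zeros. The fixed point method resembles the one used for approximate controllability of semilinear equations [FPZ].

**Proposition 11.** *Let $c\subset\Omega$ be a smooth compact arc which meets $B_3$ and is disjoint from $g(c)$ for every $g\ne1$. Let $f_0$ be $\mu$-holomorphic and without zeros near $c$, and extend it by symmetry near $Gc$. Then there are a system $U$ with $Gc\subset\operatorname{int}U$ and a sequence in $\mathcal F^\times$ converging uniformly to $f_0$ on $U$.*

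*Proof.* There is a smooth symmetric function $\Phi_0$ on $S$ without zeros. In the Neumann case take $1$, and in the orientable Dirichlet case take $i$. In the remaining case, each boundary circle of $X$ has two lifts exchanged by $\iota$. Take $e^{i\vartheta}$ on $\tilde X$, where $\vartheta$ is real, odd under $\iota$, and equal to $\pm\pi/2$ near each boundary circle, and extend it by symmetry.

For a cutoff $\chi$ equal to $1$ near $c$ and supported in a thin disc around $c$, put
$$\Phi=\Phi_0\exp\sum_{g\in G}g^\sharp\big(\chi\log(f_0/\Phi_0)\big).$$
Then $\Phi\in W^{1,p}(S)$ is symmetric, has no zeros, and equals $f_0$ on an open neighbourhood $V$ of $Gc$.

We seek $f=\Phi e^w$ with $w$ invariant. The equation $D_\mu f=0$ becomes
$$D_{\nu_w}w=R_w,\qquad \nu_w=\mu\,\frac{\bar\Phi}{\Phi}\,e^{\bar w-w},\qquad R_w=\nu_w\overline{\partial\Phi/\Phi}-\bar\partial\Phi/\Phi .$$
Both $\nu_w$ and $R_w$ are invariant, and we extend them by zero to $B_2$. Put $m=2|d\Phi/\Phi|\in L^p$. Since $R_0=0$ on $V$,
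$$|R_w|\le m\ \text{ on }\Omega,\qquad |R_w|\le m|w|\ \text{ on }V.$$

Choose a system $U\subset V$ around $Gc$ so thin that $C_0\|m\|_{L^p(U)}\le1/3$. Given $\varepsilon>0$, choose an open $U'\supset U$ with $C_0\|m\|_{L^p(U'\setminus U)}\le\varepsilon/3$.

Let $w\in C(\bar\Omega)$ be invariant, with $|w|\le\varepsilon$ on $U$. We solve $D_{\nu_w}w'=R_w$ in two parts. For the source $1_{U'}R_w$, Proposition 9(i) gives a solution bounded by $2\varepsilon/3$. For the remaining source, Proposition 9(ii) gives a solution bounded by $\varepsilon/3$ on $U$. Adding and averaging, we obtain a solution in
$$\mathcal K=\Big\{w'\text{ invariant}:\ \sup_U|w'|\le\varepsilon,\ \ \|w'\|_{W^{1,p}(\Omega)}\le C_\varepsilon\Big\},$$
where $C_\varepsilon$ does not depend on $w$.

The set $\mathcal K$ is convex and compact in $C(\bar\Omega)$. The correspondence
$$w\mapsto\{w'\in\mathcal K:\ D_{\nu_w}w'=R_w\}$$
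on $\mathcal K$ has nonempty convex values. Its graph is closed: along convergent sequences, $\nu_w$ converges uniformly, $R_w$ converges in $L^p$, and $dw'$ converges weakly. The Kakutani–Fan–Glicksberg theorem gives a fixed point $w$.

Then $\Phi e^w\in\mathcal F^\times$ and $|w|\le\varepsilon$ on $U$. Since $U$ does not depend on $\varepsilon$, the result follows. ∎

## 4. Reconstruction

### 4.1. The complex structure

As in [ALP], the complex structure is read from growth rates. Here the large parameter is the order of a pole.

Fix $q$ with $0<|q|<1$. Consider the functions $2\partial_zu$, where $u$ is as in Lemma 1 with $\deg T\le k$. They are meromorphic on $\{|z|<6\}$, with at most a pole of order $k+1$ at $0$. They form a known real vector space of dimension at least $2k$. Choose a nonzero element $h_k$ vanishing to order at least $k-1$ at $q$, and normalize it by
$$\max_{|z|\le5}\big|z^{k+1}(z-q)^{1-k}h_k(z)\big|=1.\tag{4}$$

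Let $N_q$ be a real invariant function, harmonic on $S\setminus(P\cup Gq)$, such that $N_q-\log|z-q|+\log|z|$ is harmonic on $E$. It exists because the total charge is zero, and it is unique up to a constant.

**Proposition 12.** *For $0<|x|<5$,*
$$\limsup_{k\to\infty,\ z\to x}\frac1k\log|h_k(z)|=N_q(x)+\mathrm{const}.\tag{5}$$

*Proof.* By (1), $h_k\,dz$ extends to a symmetric $\mu$-differential $\alpha_k$ on $S\setminus P$. By the mean value inequality, the left side of (5) is the growth function $\Theta$ of this sequence.

By (4), $\Theta\le\log|z-q|-\log|z|$ on $\{0<|z|<5\}$, and symmetry gives the same bound on the other sheets. Lemma 8, with $O=S\setminus\bar B_3$ and $\varepsilon=1/2$, gives
$$\|\alpha_k\|_{L^2(S\setminus B_4)}\le C\|\alpha_k\|_{L^2(B_4\setminus B_3)}.$$
Hence $\Theta<+\infty$ on $S\setminus P$.

By Proposition 6, $\Theta-N_q$ is subharmonic outside the finite set $P\cup Gq$. It is bounded above near that set, so it extends subharmonically to $S$ and is constant. The constant is finite, because (4) gives $\max_{|z|=5}|h_k|\ge4^{k-1}5^{-k-1}$. ∎

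The holomorphic subgroup of $G$ acts freely on $S$. Let $\hat X$ be the quotient, so that $X=\hat X/\tau$. The form $\omega_q=2\partial N_q$ descends to a meromorphic differential on $\hat X$. Its poles are simple, with residue $1$ at $q,\tau q$ and residue $-1$ at $0,\tau0$. By (5), it is known on $\{|z|<5\}$.

**Proposition 13.** *The ratios $\omega_q/\omega_{1/2}$ generate the field of meromorphic functions of $\hat X$ over $\mathbb C$. Consequently the data determine $S$, the action of $G$, and the embedding $\bar E\to X$.*

*Proof.* For $q\ne1/2$ the ratio is nonconstant. The generated field is therefore the pullback of the function field of a compact Riemann surface $Y$ by a nonconstant holomorphic map $\pi:\hat X\to Y$. Let $Z$ be the set of zeros and poles of $\omega_{1/2}$.

Choose $q$ such that $\pi(q)$ is a regular value outside $\pi(Z)$ and $\pi(q)\ne\pi(\tau q)$. This is possible because the antiholomorphic map $\pi\circ\tau$ cannot agree with $\pi$ on an open set. The function $\omega_q/\omega_{1/2}$ has a pole at $q$, hence at every point of the fibre through $q$. Its only poles outside $Z$ are $q$ and $\tau q$. So the fibre is $\{q\}$, and $\pi$ has degree one.

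This field is known as a field of functions on $\{|z|<5\}$. It determines $\hat X$ and the embedding of that disc. Analytic continuation then gives each $\omega_q$ on $\hat X$ and the embedding of $E$, which extends to $\bar E$ by continuity. The point $\tau q$ is the other pole of $\omega_q$ with residue $1$. This determines $\tau$ on an open set, hence everywhere. Finally, $S$ and $G$ are obtained from the conformal surface $X=\hat X/\tau$ as in Section 2. ∎

### 4.2. Reading interior convergence from the data

The surface $S$ is now known. A *weight* for a system $K$ is a real invariant harmonic function $\rho$ on $S\setminus P$ with $\rho<-2$ on $K$. Put $\|h\|_k=\|e^{-k\rho}h\|_{L^2(A)}$. For $h\in\mathcal E$, define
$$[h]_{K,\rho}=\sup_{K\cap B_5}|h|+\inf\Big\{\sum_{k=0}^ne^{-k}\|h_k\|_k:\ n\ge0,\ h_k\in\mathcal E,\ h=\sum_{k=0}^nh_k\Big\}.$$
This seminorm is determined by the data. The next result, in the spirit of the Bernstein–Walsh theorem, shows that it measures the size of a solution near $K$.

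**Proposition 14.** *Let $K$ be a system.*

*(a) For every weight $\rho$ and every compact $L\subset\operatorname{int}K$,*
$$\|\alpha_h\|_{L^2(L)}\le C[h]_{K,\rho}\quad(h\in\mathcal E),\qquad \sup_L|f|\le C[f]_{K,\rho}\quad(f\in\mathcal F).$$

*(b) For every neighbourhood $U\Subset\Omega$ of $K$ there is a weight $\rho$, chosen independently of $\mu$, such that*
$$[f]_{K,\rho}\le C\sup_U|f|\qquad(f\in\mathcal F).$$

*Proof.* (a) Let $\eta$ be a cutoff equal to $0$ near $\bar B_3$ and to $1$ outside $B_4$. Then $d(\eta\alpha_h)=d\eta\wedge dh$. Cauchy's estimates, on discs where $\rho$ oscillates by less than $1/2$, give
$$\|e^{-k\rho}d(\eta\alpha_h)\|_{L^2(A)}\le Ce^{k/2}\|h\|_k .$$
Apply Corollary 7 with $\delta=1/2$. Since $\rho<-2$ on $K$,
$$\|\alpha_h\|_{L^2(K\setminus B_4)}\le Ce^{-k}\|h\|_k .$$
Summing over a decomposition of $h$ gives the first estimate outside $B_4$. On $L\cap\bar B_4$ it follows from Cauchy's estimates and the first term of the seminorm. The second estimate follows from the first and (Q2), because the interior of each disc of $K$ meets $B_3$, where $|f|\le[f]_{K,\rho}$.

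(b) *Choice of the weight.* Let $U'$ be the interior of a system, with $K\subset U'\Subset\operatorname{int}U$. Put $Z=S\setminus(B_3\cup U')$. Each component of $B_3\cup U'$ contains a point of $P$, and stays connected when the discs of $K$ are removed. So no component of the complement of $K\cup Z$ in $S\setminus P$ is relatively compact in $S\setminus P$.

Under this condition, the Behnke–Stein form of Runge's theorem says that functions holomorphic near $K\cup Z$ are uniform limits there of functions holomorphic on $S\setminus P$. Approximate $-3$ on $K$ and $3$ on $Z$, take the real part, and average. We obtain a weight with $\rho>2$ on $Z$.

*Weighted approximation.* Let $\chi$ be an invariant cutoff supported in $U$ and equal to $1$ on $U'$. We claim that for $f\in\mathcal F$ and $k\ge0$ there is $f_k\in\mathcal F$ with
$$\|\chi f-f_k\|_k\le C\sup_U|f|.\tag{6}$$

Let $\mathcal N=\{w\in H^1(S):D_\mu w=0\text{ outside }B_1\}$. By symmetrization, it suffices to bound the distance from $\chi f$ to $\mathcal N$ for $\|\cdot\|_k$. By duality, this distance is the supremum of $\operatorname{Re}\int\chi f\psi$ over the $2$-forms $\psi$ that vanish outside $A$ and satisfy
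$$\|e^{k\rho}\psi\|_{L^2}\le1,\qquad \operatorname{Re}\int w\psi=0\quad(w\in\mathcal N).$$

Fix such a $\psi$. By the surjectivity in Proposition 9(i), there is an $L^2$ form $\beta$ of type $(1,0)$, zero on $B_1$, such that
$$\operatorname{Re}\int w\psi=\langle\beta,D_\mu w\rangle\qquad(w\in H^1(S)).$$
By (3), $d\hat\beta=\psi$. In particular $\hat\beta$ is holomorphic on $B_3$, so it vanishes there. Corollary 7, applied with $-\bar\mu$, $-\rho$ and $\delta=1$, gives $\|e^{k\rho}\beta\|_{L^2}\le Ce^k$.

The form $D_\mu(\chi f)=(f-\mu\bar f)\bar\partial\chi$ vanishes on $U'$. So only $Z$ contributes to its pairing with $\beta$, and
$$\Big|\operatorname{Re}\int\chi f\psi\Big|=|\langle\beta,D_\mu(\chi f)\rangle|\le Ce^{-2k}e^k\sup_U|f|.$$
This proves (6).

*Summation.* Put $f_{-1}=0$. The norms $\|\cdot\|_k$ and $\|\cdot\|_{k+1}$ are equivalent uniformly in $k$. Hence (6) gives $\|f_k-f_{k-1}\|_k\le C\sup_U|f|$ for all $k\ge0$. Also, $\rho>2$ at the points of $A$ where $\chi\ne1$, so $\|f-f_n\|_{n+1}$ is bounded in $n$. Use the decomposition
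$$f=\sum_{k=0}^n(f_k-f_{k-1})+(f-f_n),$$
with the last term given the index $n+1$, and let $n\to\infty$. ∎

### 4.3. The periods

We now identify $\mathcal F$ inside $\mathcal E$. For a path $c$ in $\Omega$ from $x$ to $x'$, both in $\Omega_0$, put
$$\lambda_c(h)=\int_c\alpha_h-h(x')+h(x).$$
The integral is defined through continuous local primitives. The number $\lambda_c(h)$ depends only on the class of $c$ in $H_1(\Omega,\Omega_0)\cong H_1(S,P)$. A function $h\in\mathcal E$ lies in $\mathcal F$ exactly when all the $\lambda_c(h)$ vanish; the symmetry of its extension follows from the identity theorem.

The group $H_1(S,P)$ is generated by finitely many paths of two kinds:

- lifts of simple loops in the interior of $X$ based at $0$;
- lifts of simple arcs from $0$ to $\partial X$, followed by their mirror images.

Indeed, any path can be deformed to pass between the two halves of $S$ only along paths of the second kind. The remaining pieces project to loops, and $\pi_1(X,0)$ is generated by simple loops.

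Take these paths smooth and radial in $B_6$, and remove their parts in $B_{5/2}$. We obtain arcs $c_1,\dots,c_m$ whose $G$-translates generate $H_1(\Omega,\Omega_0)$. Any two translates of a given $c_i$ are disjoint or equal. A small parallel displacement in $X$ gives a homologous arc $c_i'$ of the same kind with $Gc_i\cap Gc_i'=\emptyset$.

Choose disjoint systems $U_i,U_i'$ around $Gc_i,Gc_i'$, and smaller systems $K_i,K_i'$ around the same arcs. Let $\rho_i,\rho_i'$ be the weights given by Proposition 14(b).

**Proposition 15.** *A function $h\in\mathcal E$ belongs to $\mathcal F$ if and only if, for every $i$,*
$$\inf_{h'\in\mathcal E}\Big([h-h']_{K_i,\rho_i}+[h']_{K_i',\rho_i'}\Big)=0.\tag{7}$$

*Proof.* Let $h\in\mathcal F$. By Corollary 10, some sequence in $\mathcal F$ tends uniformly to $h$ on $U_i$ and to $0$ on $U_i'$. Proposition 14(b) gives (7).

Conversely, Proposition 14(a) and (Q2) give, for all $h'\in\mathcal E$,
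$$|\lambda_{c_i}(h)|=|\lambda_{c_i}(h-h')+\lambda_{c_i'}(h')|\le C\big([h-h']_{K_i,\rho_i}+[h']_{K_i',\rho_i'}\big).$$
So (7) implies $\lambda_{c_i}(h)=0$. By symmetry the same holds for all translates of $c_i$, and $h\in\mathcal F$. ∎

The set $\mathcal F^\times$ is now known as well. By the argument principle on $S\setminus B_4$, a function $f\in\mathcal F$ lies in $\mathcal F^\times$ exactly when
$$f\text{ has no zero in }\Omega_0\quad\text{and}\quad\int_{\partial B_4}\frac{df}f=0.\tag{8}$$

### 4.4. The interior values

Describing a point by the values that solutions take there goes back to [LU] and [Be], and underlies the Poisson embedding of [LLS]. We recognize these values through the functions without zeros, as in the Gleason–Kahane–Żelazko theorem for Banach algebras.

**Proposition 16.** *Let $f\in\mathcal F$ be nonconstant, let $y\in\Omega$ lie over the interior of $X$, and let $t\in\mathbb C$. Then $f(y)\ne t$ if and only if there are a system $K$, a component $V\ni y$ of its interior, a weight $\rho$ for $K$, and a sequence $(f_n)$ in $\mathcal F^\times$ such that*
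$$(f_n)\text{ is Cauchy for }[\,\cdot\,]_{K,\rho}\quad\text{and}\quad f_n\to f-t\text{ pointwise on }V\cap B_3.\tag{9}$$

*Proof.* Suppose $f(y)\ne t$. The fibre $\{f=t\}$ is discrete, so $y$ can be joined to $B_3\cap\Omega$ by an arc $c\subset\Omega$ that avoids this fibre and projects to a smooth embedded arc in the interior of $X$. Apply Proposition 11 to $f_0=f-t$ near $c$. It gives a sequence in $\mathcal F^\times$ converging uniformly on a system $U$. Take a smaller system $K$ around $Gc$ and the weight of Proposition 14(b). Then (9) holds.

Conversely, assume (9). By Proposition 14(a), $f_n$ converges locally uniformly on $V$. The limit is $\mu$-holomorphic and equals $f-t$ on the nonempty open set $V\cap B_3$, hence on all of $V$. Since $f$ is nonconstant and the $f_n$ have no zeros, Hurwitz's theorem gives $f(y)\ne t$. ∎

### 4.5. The reconstruction procedure

Each step below uses only the data and the results of the earlier steps.

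1. Attach the square $E$, and obtain $\mathcal H$ from Lemma 1.
2. Compute the forms $\omega_q$ by (5). Proposition 13 gives $S$, $G$, $X$ and the embedded square. Then $M$ is the closure of $X\setminus\bar E$, and $I$ is a side of the square.
3. Form $\mathcal E$. Select $\mathcal F$ by (7) and $\mathcal F^\times$ by (8).
4. Choose a nonconstant $f\in\mathcal F$. For each $y\in\Omega$ over the interior of $X$, the value $f(y)$ is the unique $t$ for which (9) cannot be satisfied.
5. Put $\mu=\bar\partial f/\overline{\partial f}$, which is defined almost everywhere on $\Omega$ by (Q1). By (2), the conductivity is given by $a-ib=(1-\mu)/(1+\mu)$.

**Proof of Theorem 2.** Assertion 3 implies 1 and 2 by change of variables.

Assume 1 or 2. The procedure has the same input for both surfaces, and it returns each of them in its isothermal charts, with the arc $I$ marked. These charts are quasiconformal. We therefore obtain a quasiconformal homeomorphism $F:M_1\to M_2$ with $F_*\sigma_1=\sigma_2$ and $F|_I=\mathrm{id}$.

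It remains to show that $F$ fixes all of $\Gamma$. Let $h$ be a smooth datum supported in $\Gamma$, and let $u_j$ be the corresponding solution on $M_j$. These solutions are continuous up to the boundary. In the Neumann case, choose the constants so that $u_1=u_2$ on $\Gamma$.

The solution $u_1-u_2\circ F$ has zero trace and zero current on $I$. Its extension by zero to $E$ is a solution in the interior of $X_1$. By (1) and (Q1), it vanishes identically.

In the Dirichlet case this gives $h=h\circ F$ on $\partial M_1$. In the Neumann case it gives, for smooth $v$ on $M_2$,
$$\int_{\partial M_1}(v\circ F)\,h=Q_{\sigma_1}(u_1,v\circ F)=Q_{\sigma_2}(u_2,v)=\int_{\partial M_2}v\,h .$$
In both cases $F(\operatorname{supp}h)=\operatorname{supp}h$. Letting the support of $h\ne0$ shrink to a point of $\Gamma$ shows that $F$ fixes that point. ∎

**Remark.** Step 2 rests on an explicit limit formula. Steps 3 and 4 are exact characterizations that involve infima and sequences in infinite-dimensional spaces. They are less explicit than the integral equations available for smooth conductivities with full data [HN, Mi], and we claim neither a finite algorithm nor a stability estimate.
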